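\documentclass[10pt]{amsart}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\debar}{\overline{\partial}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
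\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\coker}{\operatorname{coker}}

\begin{document}

\title[Nilpotent towers of non-fibred surfaces]{Nilpotent towers of non-fibred surfaces: an infinite tower from triality}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that a smooth complex projective surface with no map onto a curve of genus at least two can have a fundamental group with infinite dimensional Malcev Lie algebra. The example is the Stover surface, whose Malcev Lie algebra we determine completely: it is a toroidal Lie algebra built from $\so_8$ and its triality automorphism. We also find all the ranks in which the trivial bundle on this surface deforms to stable bundles. The smallest one greater than $1$ is $8$, and this settles a point left open by Bottini and Carini on semi-rigid sheaves.
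\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

For a finitely generated group $\Gamma$, denote by $\phi_n(\Gamma)$ the rank of the $n$-th quotient of its lower central series. The \emph{nilpotent tower} of $\Gamma$ is said to be infinite if $\phi_n(\Gamma)>0$ for every $n$, i.e., if the Malcev Lie algebra of $\Gamma$ is infinite dimensional. A compact K\"ahler manifold is called \emph{fibred} if it admits a holomorphic map onto a curve of genus $\ge 2$; its fundamental group then inherits an infinite tower from the curve. Our first result says that fibrations are not the only source of infinite towers.

\begin{theorem}\label{thm.main1}
There exists a smooth complex projective surface which is not fibred and whose fundamental group has an infinite nilpotent tower.
\end{theorem}

The problem of finding projective surfaces with interesting nilpotent towers was posed by Bogomolov and Tschinkel \cite[Problem 1.1]{BT}, and its substance lies in the non-fibred case. Two-step nilpotent K\"ahler groups come from the constructions of Sommese and Van de Ven \cite{SV}, Campana \cite{Cam}, and Carlson and Toledo \cite{CT}. Non-fibred Lagrangian surfaces, whose towers have a non-trivial second step, were found in \cite{BT,Sch,BPS}. A third step appears in \cite{ATV} and, for an affine surface, in \cite{PR}. In the opposite direction, Aprodu, Farkas, Papadima, Raicu and Weyman \cite{AFPRW} proved that for a non-fibred manifold the tower of the \emph{metabelian} quotient of the fundamental group is always finite, with length bounded in terms of $b_1$. To the best of our knowledge it was not known whether the whole tower has to be finite as well.

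The surface of Theorem~\ref{thm.main1} is the ball quotient $S$ of Euler number $63$ discovered by Stover \cite{Sto}. D\v{z}ambi\'c and Roulleau \cite{DR} showed that $S$ is not fibred and computed the first two steps of its tower, cf. also \cite{ST}. We compute all of them. Let
\[ \g=\so_8(\C)=\g_0\oplus\g_1\oplus\g_{-1}\]
be the $\Z/3$-grading defined by triality, with $\g_0$ of type $G_2$. Then Theorem~\ref{thm.main1} is contained in the following more precise statement.

\begin{theorem}\label{thm.main2}
Let $\Gamma$ be the fundamental group of the Stover surface. The complex Malcev Lie algebra of $\Gamma$ is the degree completion of the central extension $\ft$, described in Definition~\ref{def.t}, of the Lie algebra
\[ \fa=\bigoplus_{\substack{p,q\ge 0\\ p+q>0}}\g_{p-q}\,x^py^q\ \subset\ \g\otimes\C[x,y]\,.\]
In particular:
\begin{enumerate}
\item $\phi_1(\Gamma)=14$, $\phi_2(\Gamma)=28$, and for every $k\ge 1$
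\[ \phi_{3k}(\Gamma)=29k+13,\qquad \phi_{3k+1}(\Gamma)=29k+14,\qquad \phi_{3k+2}(\Gamma)=29k+29\,;\]
\item the Malcev Lie algebra of $\Gamma$ is not solvable, and it contains no non-abelian free Lie algebra.
\end{enumerate}
\end{theorem}

The proof goes as follows. By formality, the Malcev Lie algebra is defined by the quadratic relations dual to the cup product on $H^1(S)$. These relations are equivariant for the finite group $U_3(3)$, which acts on $S$. Since the representations involved are multiplicity free, the relations are in fact equivariant for the reductive group $G_2\supset U_3(3)$, which does not act on $S$. Once this is noticed, one sees that they hold in $\fa$, and this already gives Theorem~\ref{thm.main1}. The main work is to show that the quadratic relations present $\ft$ exactly. We do this by induction on the degree, one isotypic component at a time. The only input on $S$ is the result of \cite{DR} recalled in Theorem~\ref{thm.DR}. Its proof in \cite{DR} uses a computer calculation; none is used here.

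The same relations cut out the Kuranishi spaces of the trivial bundles on $S$. Bottini and Carini \cite{BC} call a stable sheaf $\mathcal F$ \emph{semi-rigid} if all the Jordan--H\"older factors of the small deformations of $\mathcal F\oplus \mathcal F$ are deformations of $\mathcal F$. They prove that $\Oh_X$ is semi-rigid exactly when $X$ is not fibred. They leave open whether, for $\mathcal F$ semi-rigid, a higher multiple $\mathcal F^{\oplus n}$ can deform to a stable sheaf. The last result of this paper shows that this does happen, already for line bundles on a surface.

\begin{theorem}\label{thm.main3}
Let $S$ be the Stover surface, with any polarisation, and let $\Gamma=\pi_1(S)$. For an integer $n\ge 2$ the following are equivalent:
\begin{enumerate}
\item the bundle $\Oh_S^{\oplus n}$ has arbitrarily small deformations that are stable, in the sense of slope or of Gieseker;
\item the trivial representation $\Gamma\to\GL_n(\C)$ is a limit of irreducible representations;
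\item $n$ is a product of dimensions of irreducible representations of $\so_8(\C)$.
\end{enumerate}
The first such integers are $8,\,28,\,35,\,56,\,64,\,112,\,160$.
\end{theorem}

\section{Triality and the toroidal Lie algebra $\ft$}
\label{sec.t}

\subsection{Preliminaries and notation}

We work over $\C$, and we refer to \cite[Lecture 22]{FH} for the representations of $G_2$. Let $\g_0$ be the Lie algebra of $G_2$. For $d=1,7,14,27,64$ we denote by $V_d$ the irreducible representation of dimension $d$, so that $\g_0\cong V_{14}$, and we put $V=V_7$. In terms of the fundamental weights, $V_7,V_{14},V_{27},V_{64}$ have highest weights $\varpi_1,\varpi_2,2\varpi_1,\varpi_1+\varpi_2$. The eigenvalues of the Casimir operator on them are proportional to
\begin{equation}\label{eq.casimir}
12,\quad 24,\quad 28,\quad 42\,.
\end{equation}

The space $V$ carries an invariant symmetric form $(-,-)$ and an invariant cross product $\times$. We fix an orthonormal basis $e_1,\ldots,e_7$. For $b\in V$ we consider the endomorphisms $L_b(v)=b\times v$ and $bb^t(v)=(b,v)b$. Then $L_b$ is skew-symmetric, and
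\[ L_b^2=bb^t-(b,b)\Id,\qquad [D,L_b]=L_{Db}\quad\text{for } D\in\g_0\,.\]
We identify $T\in\End(V)$ with $\sum_k e_k\otimes Te_k\in V\otimes V$. There are multiplicity free decompositions
\begin{equation}\label{eq.decomp}
\End(V)=V_1\oplus V_{27}\oplus V_7\oplus V_{14},\qquad V\otimes\g_0=V_7\oplus V_{27}\oplus V_{64}\,.
\end{equation}
The four summands of $\End(V)$ are the scalars, the traceless symmetric endomorphisms, the endomorphisms $L_b$, and $\g_0$. They are mutually orthogonal for the trace form. We write $\g_0^\perp=V_1\oplus V_{27}\oplus V_7$.

The Lie algebra $\g=\so_8(\C)$ has an automorphism of order three whose eigenspaces give a $\Z/3$-grading $\g=\g_0\oplus\g_1\oplus\g_{-1}$, with $\g_{\pm1}\cong V$ as $\g_0$-modules \cite[\S 8.3]{Kac}. The Killing form $\kappa$ of $\g$ pairs $\g_i$ with $\g_{-i}$. We choose equivariant isomorphisms $V\to\g_{\pm1}$, $v\mapsto v^{\pm}$, such that $\kappa(u^+,v^-)=(u,v)$. For $u,v\in V$ define $D_{u,v}\in\g_0$ by
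\[ \kappa(D_{u,v},D)=(Du,v)\qquad\text{for every } D\in\g_0\,,\]
and note that $D_{u,v}=-D_{v,u}$. The invariance of $\kappa$ and \eqref{eq.decomp} give
\begin{equation}\label{eq.brackets}
[D,v^\pm]=(Dv)^\pm,\qquad [u^\pm,v^\mp]=D_{u,v},\qquad [u^\pm,v^\pm]=c_\pm\,(u\times v)^\mp
\end{equation}
for some constants $c_\pm$.

\begin{lemma}\label{lem.perfect}
The constants $c_\pm$ are non-zero, and $[\g_i,\g_j]=\g_{i+j}$ for all $i,j\in\Z/3$.
\end{lemma}

\begin{proof}
Suppose that $c_+=0$ or $c_-=0$. The Jacobi identity then gives $D_{u,b}\,v=D_{v,b}\,u$ for all $u,v,b\in V$. For fixed $b$, the trilinear form $(D_{u,b}\,v,t)$ is thus symmetric in $u,v$ and skew-symmetric in $v,t$, so it vanishes. This is absurd. The second assertion now follows from \eqref{eq.brackets}, since every $\g_i$ is irreducible.
\end{proof}

\subsection{The Lie algebra $\ft$}

For a monomial $w=x^py^q$ we write $|w|=p-q\in\Z/3$, and we put $\{x^py^q,x^ry^s\}=ps-qr$. Let $Z_w=\C z_w$ be a one dimensional space if
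\[ |w|=0,\qquad p\ge1,\qquad q\ge1,\qquad w\ne xy\,.\]
In all other cases put $Z_w=0$ and $z_w=0$.

\begin{definition}\label{def.t}
We denote by $\ft=\bigoplus_{w\ne1}\ft_w$, with $\ft_w=\g_{|w|}\,w\oplus Z_w$, the Lie algebra in which the elements $z_w$ are central and
\[ [a\,m,\,b\,m']=[a,b]\,mm'+\{m,m'\}\,\kappa(a,b)\,z_{mm'}\]
for monomials $m,m'\neq1$ and $a\in\g_{|m|}$, $b\in\g_{|m'|}$.
\end{definition}

The Jacobi identity holds because $\kappa([a_1,a_2],a_3)$ is invariant under cyclic permutations and
\[ \{m_1m_2,m_3\}+\{m_2m_3,m_1\}+\{m_3m_1,m_2\}=0\,.\]
This is the usual toroidal cocycle \cite{Kas}, with its component in degree $xy$ omitted. The quotient of $\ft$ by $\bigoplus Z_w$ is the Lie algebra $\fa$ of Theorem~\ref{thm.main2}. The group $G_2$ acts on $\ft$, trivially on each $Z_w$.

\begin{lemma}\label{lem.generated}
The Lie algebra $\ft$ is generated by $\ft_x\oplus\ft_y$.
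\end{lemma}

\begin{proof}
Let $w=x^py^q$ have degree $\geq 2$. By Lemma~\ref{lem.perfect}, at least one of $[\ft_x,\ft_{w/x}]$ and $[\ft_y,\ft_{w/y}]$ is defined and maps onto $\ft_w/Z_w$. If $Z_w\ne0$, then $p,q\ge 1$ and
\[ \sum_k\,[e_k^+x,\;e_k^-\,(w/x)]=7q\,z_w\,.\]
We conclude by induction on the degree.
\end{proof}

\subsection{Finite dimensional representations}

Let the group $\mu_3$ of cube roots of unity act on $\C^2$ by $(x,y)\mapsto(\zeta x,\zeta^{-1}y)$. Its ring of invariants is $A=\C[x^3,xy,y^3]$. For every $P\in\C^2\setminus\{0\}$, evaluation at $P$ is a surjective morphism of Lie algebras $\ev_P\colon\ft\to\fa\to\g$. The next result is the analogue for $\ft$ of the classification of Neher, Savage and Senesi for equivariant map algebras \cite{NSS}.

\begin{proposition}\label{prop.irreps}
The finite dimensional irreducible representations of $\ft$ are exactly the tensor products
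\[ \chi\otimes\ev_{P_1}^*W_1\otimes\cdots\otimes\ev_{P_r}^*W_r,\qquad r\ge0\,,\]
where $\chi$ is one dimensional, the points $P_i\in\C^2\setminus\{0\}$ lie in distinct $\mu_3$-orbits, and the $W_i$ are finite dimensional irreducible representations of $\g$.
\end{proposition}

\begin{proof}
Let $f\colon\ft\to\fs$ be a surjection onto a finite dimensional simple Lie algebra. We claim that $\ker f=\ker\ev_P$ for some $P\ne0$.

The map $f$ kills the centre, so it factors through $\fa$. This is a finitely generated $A$-module with $A$-bilinear bracket. If $u\in\fa$ satisfies $f(u)=0$ and $\alpha\in A$, then $[f(\alpha u),f(v)]=[f(u),f(\alpha v)]=0$ for every $v$, whence $f(\alpha u)=0$. Thus $A$ acts on $\fs$. It commutes with the adjoint action, so it acts by scalars. Therefore $f$ factors through $\fa/\fm\fa$, where $\fm\subset A$ is the maximal ideal of the orbit of a point $P\in\C^2$.

If $P=0$, then $\fa/\fm\fa$ is finite dimensional and positively graded, hence nilpotent, and this is impossible. So $P\ne0$, and we assume $x(P)\ne0$, the other case being similar. Then $x^3$ acts on $\fa/\fm\fa$ as a non-zero scalar. For every monomial $m$ and $k\gg0$ we have $x^{3k}m\in Ax^i$ for some $i\in\{1,2,3\}$. Hence $\fa/\fm\fa$ is spanned by $\g_1x$, $\g_{-1}x^2$ and $\g_0x^3$, and $\ev_P$ induces an isomorphism $\fa/\fm\fa\cong\g$. This proves the claim. It also shows that $\ker\ev_P=\ker\ev_{P'}$ if and only if $P$ and $P'$ are in the same orbit.

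The image of $\ft$ in a finite dimensional irreducible representation is a semisimple Lie algebra, possibly extended by the scalars \cite[\S19.1]{Hum}. Applying the claim to its simple factors, we see that the representation has the stated form. Conversely, surjections onto simple Lie algebras with pairwise distinct kernels give a surjection onto the product, so all the listed representations are irreducible.
\end{proof}

\section{A quadratic presentation of $\ft$}
\label{sec.presentation}

\begin{definition}\label{def.q}
We denote by $\fq$ the Lie algebra generated by symbols $X_v,Y_v$, linear in $v\in V$, subject to the relations
\begin{align}
&\sum_k[X_{e_k},X_{De_k}]=0,\qquad \sum_k[Y_{e_k},Y_{De_k}]=0 &&\text{for } D\in\g_0\,,\label{eq.R1}\\
&\sum_k[X_{Te_k},Y_{e_k}]=0 &&\text{for } T\in\g_0^\perp\,.\label{eq.R2}
\end{align}
\end{definition}

The group $G_2$ acts on $\fq$. We grade $\fq=\bigoplus_{w\neq 1}\fq_w$ by monomials, with $X_v$ in degree $x$ and $Y_v$ in degree $y$. For $D\in\g_0$, $T\in\g_0^\perp$ and $b\in V$ we have
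\[ \Bigl(\sum_k e_k\times De_k,\;b\Bigr)=-\tr(DL_b)=0,\qquad \kappa\Bigl(\sum_kD_{Te_k,e_k},\;D\Bigr)=\tr(DT)=0\,.\]
Together with \eqref{eq.brackets} and $z_{xy}=0$, this shows that there is an equivariant morphism
\[ \psi\colon\fq\to\ft,\qquad X_v\mapsto v^+x,\qquad Y_v\mapsto v^-y\,.\]
It is surjective by Lemma~\ref{lem.generated}. This section is devoted to its injectivity.

\begin{theorem}\label{thm.presentation}
The morphism $\psi\colon\fq\to\ft$ is an isomorphism.
\end{theorem}

The part of this statement involving only $x$ concerns a nilradical in the affine Lie algebra $D_4^{(3)}$, and could also be deduced from the theorem of Garland and Lepowsky \cite{GL}. For presentations of untwisted current algebras over rings without unit we refer to \cite{Zus}.

\subsection{Some equivariant linear algebra}

A submodule of one of the modules \eqref{eq.decomp} contains a given summand as soon as it projects non-trivially onto it. We use this repeatedly.

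\begin{lemma}\label{lem.products}
Let $b$ range over $V$, let $D,D'$ range over $\g_0$, and let $T$ range over $\g_0^\perp$.
\begin{enumerate}
\item The map $V\otimes\g_0\to\End(V)$, $b\otimes D\mapsto L_bD$, has image $V_7\oplus V_{27}$ and kernel $V_{64}$.
\item The span of the products $D'D$ contains $V_1\oplus V_{14}\oplus V_{27}$.
\item The span of the products $DT$ contains $V_7\oplus V_{14}\oplus V_{27}$.
\item The products $L_bT$ span $\End(V)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The transpose of $L_bD$ is $DL_b$. So the skew-symmetric part of $L_bD$ is $-\frac12L_{Db}$, and the image contains $V_7$. Now choose $b$ with $(b,b)\ne0$, and $D\ne0$ with $Db=0$; such a $D$ exists since $\dim\g_0>\dim V$. Then $L_bD$ is symmetric and traceless. It is non-zero because $L_b^2D=-(b,b)D$. Hence the image contains $V_{27}$, and the rest follows from \eqref{eq.decomp}.

(2) The span contains the commutators and the Casimir operator, which give $V_{14}$ and $V_1$. For $D\neq 0$ in a Cartan subalgebra, $D^2$ is symmetric, non-zero and not invertible, and this gives $V_{27}$.

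(3) Take $T=\Id$ and $T=L_b$, and use (1).

(4) Taking $T=\Id$ we get $V_7$. For $(b,b)\ne0$, the symmetric endomorphism $L_b^2$ has non-zero trace and is not a scalar, so we get $V_1$ and $V_{27}$. Finally, by (1) there exist $b$, $D$ and a symmetric $T$ with $\tr(DL_bT)\ne0$. Then $L_bT$ has a non-zero component in $V_{14}$.
\end{proof}

\begin{lemma}\label{lem.omega}
The equivariant endomorphism of $V\otimes\g_0$ defined by
\[ \theta(b\otimes D)=\sum_k e_k\otimes D_{De_k,b}\]
is injective on $V_{27}\oplus V_{64}$.
\end{lemma}

\begin{proof}
Let $\{E_a\}$ be a $\kappa$-orthonormal basis of $\g_0$. Pairing $\theta(b\otimes D)$ with $u\otimes D'$ gives
\begin{align*}
(D'Du,b)&=([D',D]u,b)-(D'u,Db)\\
&=\sum_a(u,E_ab)\,\kappa(D',[E_a,D])-(D'u,Db)\,.
\end{align*}
The last term factors through the action map $V\otimes\g_0\to V$, $b\otimes D\mapsto Db$, which vanishes on $V_{27}\oplus V_{64}$. On this submodule $\theta$ is therefore equal to $\sum_aE_a\otimes\ad E_a$. The latter operator acts on $V_d\subset V\otimes\g_0$ by $\frac12(C_d-C_7-C_{14})$, where $C_d$ is the Casimir eigenvalue on $V_d$. By \eqref{eq.casimir} this scalar is non-zero for $d=27$ and $d=64$.
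\end{proof}

\begin{lemma}\label{lem.annihilator}
Let $\xi=\sum_jv_j\otimes D_j\in V\otimes\g_0$ and $v_0\in V$ be such that
\[ \sum_jD_jTv_j+Tv_0=0\qquad\text{for every } T\in\g_0^\perp\,.\]
Then $\xi=0$ and $v_0=0$.
\end{lemma}

\begin{proof}
Take $T=uu^t$ and pair with $u$. Since the $D_j$ are skew-symmetric we obtain $(u,v_0)(u,u)=0$ for every $u$, so $v_0=0$.

The tensors $\xi$ with $\sum_j D_jTv_j=0$ for all $T\in\g_0^\perp$ form a submodule $N$. For $\xi\in N$, the choice $T=\Id$ gives $\sum_j D_jv_j=0$, and then the choice $T=L_b$ gives
\[ 0=\sum_jD_j(b\times v_j)=\sum_j(D_jb)\times v_j=-\sum_jL_{v_j}D_j\,b\,.\]
By Lemma~\ref{lem.products}(1) we get $N\subseteq V_{64}$. If $N\ne0$, it contains the highest weight vector of $V_{64}$, which is a decomposable tensor $v\otimes D\neq 0$. Then $DTv=0$ for every symmetric $T$. But every vector of $V$ has the form $Tv$ with $T$ symmetric, so $D=0$, a contradiction.
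\end{proof}

\subsection{The inductive step}

Throughout this subsection we fix a monomial
\[ w=x^py^q,\qquad p\ge2,\qquad p+q\ge3\,,\]
and we assume that $\psi$ is an isomorphism in all total degrees smaller than $p+q$. In those degrees we identify $\fq$ with $\ft$, and we drop the monomial from the notation when it is clear from the context. Since $\fq$ is generated in total degree one,
\[ \fq_w=P+Q,\qquad P=[\fq_x,\fq_{w/x}],\qquad Q=[\fq_y,\fq_{w/y}]\,,\]
with $Q=0$ if $q=0$.

\begin{lemma}\label{lem.P}
The module $P$ is a quotient of $V_7$ if $|w|\ne0$, and of $V_1\oplus V_{14}$ if $|w|=0$.
\end{lemma}

\begin{proof}
Let $D\in\g_0$ and $b\in\fq_{w/x^2}$; note that $w/x^2\neq 1$. By \eqref{eq.R1}, the Jacobi identity and the skew-symmetry of $D$,
\[ 0=\sum_k\bigl[[X_{e_k},X_{De_k}],b\bigr]=2\sum_k\bigl[X_{e_k},[X_{De_k},b]\bigr]\,.\]
Hence $P$ is a quotient of the cokernel of
\[ \mu\colon\fq_{w/x^2}\otimes \g_0\to V\otimes\fq_{w/x},\qquad \mu(b\otimes D)=\sum_ke_k\otimes[X_{De_k},b]\,,\]
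and this map can be computed in $\ft$ by \eqref{eq.brackets}.

If $|w|=0$, then $\fq_{w/x^2}=\g_1$ and $\fq_{w/x}=\g_{-1}$. The target of $\mu$ is $\End(V)$, and $\mu(b^+\otimes D)=-c_+L_bD$. By Lemma~\ref{lem.products}(1), the cokernel is $V_1\oplus V_{14}$.

If $|w|=-1$, then $\g_0\subseteq\fq_{w/x^2}$ and $\fq_{w/x}=\g_1$. We have $\mu(D'\otimes D)=-D'D$. By Lemma~\ref{lem.products}(2), the cokernel is a quotient of $V_7$.

If $|w|=1$, then $\fq_{w/x^2}=\g_{-1}$ and $\fq_{w/x}=\g_0\oplus Z_{w/x}$. Since $\{x,w/x^2\}=q$,
\[ \mu(b^-\otimes D)=\theta(b\otimes D)-q\,Db\otimes z_{w/x}\,.\]
The target is $V_7\oplus V_{27}\oplus V_{64}\oplus(V\otimes Z_{w/x})$. By Lemma~\ref{lem.omega}, the image contains $V_{27}\oplus V_{64}$. If $Z_{w/x}\ne0$ then $q\ne0$, and the second term shows that $\mu$ is non-zero on the summand $V_7$ of the source. In both cases the cokernel is a quotient of $V_7$.
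\end{proof}

\begin{lemma}\label{lem.Q}
If $|w|\ne0$, then $\fq_w=P$. If $|w|=0$, then $G_2$ acts trivially on $\fq_w/P$.
\end{lemma}

\begin{proof}
We may assume $q\ge1$. Let $T\in\g_0^\perp$ and $b\in\fq_{w/xy}$. By \eqref{eq.R2} and the Jacobi identity,
\[ \sum_k\bigl[Y_{e_k},[X_{Te_k},b]\bigr]=\sum_k\bigl[X_{Te_k},[Y_{e_k},b]\bigr]\in P\,.\]
Hence $\fq_w/P$ is a quotient of the cokernel of
\[ \nu\colon\fq_{w/xy}\otimes\g_0^\perp\to V\otimes\fq_{w/y},\qquad \nu(b\otimes T)=\sum_ke_k\otimes[X_{Te_k},b]\,.\]

If $|w|=0$, then $\g_0\subseteq\fq_{w/xy}$ and $\fq_{w/y}=\g_1$. We have $\nu(D\otimes T)=-DT$. By Lemma~\ref{lem.products}(3), the cokernel is a quotient of $V_1$.

If $|w|=1$, then $\fq_{w/xy}=\g_1$ and $\fq_{w/y}=\g_{-1}$. We have $\nu(b^+\otimes T)=-c_+L_bT$. By Lemma~\ref{lem.products}(4), the map $\nu$ is surjective.

If $|w|=-1$, then $\fq_{w/xy}=\g_{-1}$ and $\fq_{w/y}=\g_0\oplus Z_{w/y}$. Since $\{x,w/xy\}=q-1$,
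\[ \nu(b^-\otimes T)=\sum_ke_k\otimes\bigl(D_{Te_k,b}+(q-1)(Te_k,b)\,z_{w/y}\bigr)\,.\]
A linear form on the target is given by a tensor $\xi=\sum_jv_j\otimes D_j\in V\otimes\g_0$ and a vector $v_0\in V$, with $v_0=0$ if $Z_{w/y}=0$. It vanishes on the image of $\nu$ exactly when
\[ \sum_jD_jTv_j+(q-1)Tv_0=0\qquad\text{for every } T\in\g_0^\perp\,.\]
Lemma~\ref{lem.annihilator} then gives $\xi=0$ and $(q-1)v_0=0$. As $Z_{w/y}\ne0$ implies $q\ge2$, the linear form is zero. So $\nu$ is surjective.
\end{proof}

It remains to bound the invariants. This is the familiar computation of the central extensions of a current algebra, cf. \cite{Kas}.

\begin{lemma}\label{lem.invariants}
If $|w|=0$, then $\dim\fq_w^{G_2}\le\dim Z_w$.
\end{lemma}

\begin{proof}
Let $\pi\colon\fq_w\to\fq_w^{G_2}$ be the equivariant projection. For every divisor $m\ne1,w$ of $w$, Schur's lemma gives a unique $f(m)\in\fq_w^{G_2}$ such that
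\[ \pi\bigl[a\,m,\;b\,(w/m)\bigr]=\kappa(a,b)\,f(m),\qquad a\in\g_{|m|},\quad b\in\g_{-|m|}\,.\]
The skew-symmetry of the bracket gives $f(m)+f(w/m)=0$.

Let $w=m_1m_2m_3$ with all $m_i\ne1$, and let $a_i\in\g_{|m_i|}$. We have $\pi[z_{m_1m_2},a_3m_3]=0$, because $z_{m_1m_2}$ is invariant and $\g_{|m_3|}$ is a non-trivial irreducible module. Applying $\pi$ to the Jacobi identity for the elements $a_im_i$ we therefore obtain
\[ \kappa([a_1,a_2],a_3)\,\bigl(f(m_1m_2)+f(m_2m_3)+f(m_3m_1)\bigr)=0\,.\]
By Lemma~\ref{lem.perfect} the first factor is non-zero for suitable $a_i$. Hence $f(m_1m_2)=f(m_1)+f(m_2)$. It follows that $f(x^iy^j)=i\,f(x)+j\,f(y)$, where we put $f(y)=0$ if $q=0$. The relation $f(x)+f(w/x)=0$ now reads
\[ p\,f(x)+q\,f(y)=0\,.\]
Since $\fq_w=P+Q$, with $\fq_{w/x}=\g_{-1}$ and (if $q\geq 1$) $\fq_{w/y}=\g_1$, the space $\fq_w^{G_2}$ is spanned by $f(x)$ and $f(y)$. It is thus zero if $q=0$. If $q\ge1$ it has dimension at most $1=\dim Z_w$.
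\end{proof}

\noindent\textbf{Proof of Theorem~\ref{thm.presentation}.}
Since $\psi$ is surjective, it suffices to show that $\dim\fq_w\le\dim\ft_w$ for every $w$. We argue by induction on the total degree. The case of degree one is clear. In degree two, $\fq_{x^2}$ and $\fq_{y^2}$ are isomorphic to $\bigwedge^2V/V_{14}\cong V_7$, and $\fq_{xy}\cong\End(V)/\g_0^\perp\cong V_{14}$, as required.

Let $w=x^py^q$ with $p+q\ge3$. As $\g_0^\perp$ is stable under transposition, exchanging $X_v$ and $Y_v$ defines an automorphism of $\fq$. The dimension of $\ft_w$ is also symmetric in $p,q$, so we may assume $p\ge2$. If $|w|\ne0$, Lemmas~\ref{lem.P} and~\ref{lem.Q} give $\dim\fq_w\le7$. If $|w|=0$, the same lemmas show that $\fq_w/\fq_w^{G_2}$ is a quotient of $V_{14}$, and Lemma~\ref{lem.invariants} gives $\dim\fq_w\le14+\dim Z_w$. \qed

\section{Review of holonomy Lie algebras and small deformations}
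\label{sec.review}

In this section $M$ is a smooth connected complex projective variety with a polarisation, and $\Gamma=\pi_1(M)$. We fix a K\"ahler form in the class of the polarisation, and we rescale the volume form to have total mass one.

\subsection{Formality and local systems}

The \emph{holonomy Lie algebra} $\h(M)$ is the quotient of the free Lie algebra on $H_1(M,\C)$ by the quadratic relations
\[ K^\perp\subseteq\textstyle\bigwedge^2H_1(M,\C),\qquad K=\ker\bigl(\bigwedge^2H^1(M,\C)\to H^2(M,\C)\bigr)\,.\]
It is graded, with generators in degree one. The following is a standard consequence of formality \cite{DGMS,Mor}; see also \cite[Chapter 3]{ABCKT}.

\begin{theorem}\label{thm.formality}
The complex Malcev Lie algebra of $\Gamma$ is isomorphic, as a filtered Lie algebra, to the degree completion of $\h(M)$. In particular $\phi_n(\Gamma)=\dim\h(M)_n$.
\end{theorem}

By \cite[Appendix A]{Qui}, it follows that the group algebra $\C\Gamma$ and the enveloping algebra $U\h(M)$ have isomorphic completions at their augmentation ideals. The next statement is a form of the Goldman--Millson theorem \cite{GM} that keeps track of irreducibility.

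\begin{proposition}\label{prop.betti}
The trivial representation $\Gamma\to\GL_n(\C)$ is a limit of irreducible representations if and only if $\h(M)$ has an irreducible representation of dimension $n$.
\end{proposition}

\begin{proof}
Let $R=\C[[s]]$. Homomorphisms $\Gamma\to\GL_n(R)$ that are trivial modulo $s$ correspond bijectively to morphisms of Lie algebras $\h(M)\to s\,\gl_n(R)$. Indeed, both are the same thing as continuous homomorphisms from the common completed algebra to $M_n(R)$ that send the augmentation ideal into $sM_n(R)$.

Under this correspondence the images of $\C\Gamma$ and of $U\h(M)$ span the same $R$-submodule of $M_n(R)$. This is because the two spans agree modulo every power of $s$, and submodules of $M_n(R)$ are closed. By Burnside's theorem, one representation is absolutely irreducible over $\C((s))$ if and only if the other one is.

The irreducible representations form Zariski open subsets of the affine varieties $\Hom(\Gamma,\GL_n(\C))$ and $\Hom(\h(M),\gl_n(\C))$. A point lies in the closure, Zariski or classical, of such a subset if and only if it is the centre of a formal arc whose generic point lies in the subset. So the trivial representation of $\Gamma$ is a limit of irreducible ones exactly when the zero representation of $\h(M)$ is. Since $\h(M)$ is graded, rescaling the generators contracts every irreducible representation to zero, and the statement follows.
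\end{proof}

\subsection{Stable deformations of the trivial bundle}

The harmonic $(0,i)$-forms on $M$ are the conjugates of the holomorphic $i$-forms. In particular they are closed, and a product of two of them is again harmonic. Consequently the Kuranishi family of $\Oh_M^{\oplus n}$ consists of the bundles
\[ E_B=(M\times\C^n,\ \debar+B),\qquad B\in H^{0,1}(M)\otimes\gl_n(\C),\qquad B\wedge B=0\,,\]
for $B$ near zero, cf. \cite[Chapter VII]{Kob}.

View $B$ as a linear map $H_1(M,\C)\to\gl_n(\C)$ vanishing on $H^{1,0}(M)^\vee$. The equation $B\wedge B=0$ then says precisely that $B$ extends to a representation of $\h(M)$. We call $B$ irreducible if this representation is irreducible. The following proposition is a special case of known results on small deformations of polystable bundles, see \cite{BS}; we include a direct proof.

\begin{proposition}\label{prop.stable}
Let $B$ be as above, with $n\ge2$. If $B$ is reducible, then $E_B$ is not Gieseker stable. If $B$ is irreducible, then $E_{sB}$ is slope stable for every sufficiently small $s>0$.
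\end{proposition}

\begin{proof}
A non-zero proper invariant subspace of $\C^n$ gives a topologically trivial holomorphic subbundle of $E_B$. By Riemann--Roch it has the same reduced Hilbert polynomial as $E_B$. This proves the first assertion.

Now let $B=\sum_a\eta_aB_a$ be irreducible, where the $\eta_a$ form an $L^2$-orthonormal basis of $H^{0,1}(M)$. The conjugacy class of an irreducible tuple of matrices is closed, so it contains a point of minimal norm. At such a point $\sum_a[B_a,B_a^*]=0$, cf. \cite{King}. Conjugating $B$ does not change the isomorphism class of $E_{sB}$, so we may assume that this identity holds.

The Chern connection of $E=E_{sB}$ for the constant metric has curvature $-s^2(B\wedge B^*+B^*\wedge B)$. Its mean curvature is thus $s^2H$, where $H$ does not depend on $s$. The integral $\int_MH$ is a multiple of $\sum_a[B_a,B_a^*]$, hence zero.

Let $F\subset E$ be a saturated subsheaf of rank $r$, with $0<r<n$, and let $\pi$ be the orthogonal projection onto $F$. By \cite[Lemma 3.2]{Sim}, the degree of $F$ is a positive multiple of
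\[ d=s^2\int_M\tr(\pi H)-\|\debar_E\pi\|^2\,,\]
where the norms are $L^2$-norms; in particular $\pi$ is of Sobolev class $L^2_1$. Write $\pi=\pi_0+\pi'$, with $\pi_0$ constant and $\int_M\pi'=0$. Then
\[ \debar_E\pi=\bigl(\debar\pi'+s[B,\pi_0]\bigr)+s[B,\pi']\,.\]
The two terms in parentheses are orthogonal, since the first is $\debar$-exact and the second is harmonic.

Below $\lambda,\delta,C$ are positive constants independent of $s$ and $F$. The Poincar\'e inequality gives $\|\debar\pi'\|^2\ge\lambda\|\pi'\|^2$. By Schur's lemma $[B,-]$ is injective on traceless matrices, and $\tr\pi_0=r$. Therefore
\[ \|[B,\pi_0]\|^2\ge\delta\,\bigl\|\pi_0-\tfrac rn\Id\bigr\|^2=\delta\Bigl(\tfrac{r(n-r)}n-\|\pi'\|^2\Bigr)\ge\delta\bigl(\tfrac12-\|\pi'\|^2\bigr)\,.\]
Using $\|\alpha+\beta\|^2\ge\frac12\|\alpha\|^2-\|\beta\|^2$, we find for $s$ small
\[ \|\debar_E\pi\|^2\ge\tfrac\lambda2\|\pi'\|^2+\tfrac\delta4s^2-Cs^2\|\pi'\|^2\ge\tfrac\lambda4\|\pi'\|^2+\tfrac\delta4s^2\,.\]
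On the other hand, since $\int_MH=0$,
\[ s^2\int_M\tr(\pi H)=s^2\int_M\tr(\pi'H)\le Cs^2\|\pi'\|\le\tfrac\lambda4\|\pi'\|^2+\tfrac{C^2}\lambda s^4\,.\]
Hence $d\le\frac{C^2}{\lambda}s^4-\frac\delta4s^2$. This is negative for $s$ small, independently of $F$, while $\deg E=0$.
\end{proof}

\section{The Stover surface}
\label{sec.stover}

The Stover surface $S$ is a smooth compact arithmetic quotient of the complex $2$-ball, with Euler number $63$, irregularity $7$ and automorphism group $U_3(3)\times\Z/3$, see \cite{Sto}. The simple group $U_3(3)$, of order $6048$, has exactly one self-dual irreducible representation of dimension $7$. Following \cite{DR} we call it $\chi_3$. One has
\begin{equation}\label{eq.finite}
\textstyle\bigwedge^2\chi_3=\chi_3\oplus\chi_6,\qquad \chi_3\otimes\chi_3=\chi_1\oplus\chi_3\oplus\chi_6\oplus\chi_{10}\,,
\end{equation}
where $\chi_1,\chi_6,\chi_{10}$ are irreducible of dimensions $1,14,27$.

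\begin{theorem}[{D\v{z}ambi\'c--Roulleau \cite[Theorems 1 and 5]{DR}}]\label{thm.DR}
The surface $S$ is not fibred. As representations of $U_3(3)$:
\begin{enumerate}
\item $H^{1,0}(S)\cong H^{0,1}(S)\cong\chi_3$;
\item the kernel of $\bigwedge^2H^{1,0}(S)\to H^{2,0}(S)$ is isomorphic to $\chi_3$;
\item the kernel of $H^{1,0}(S)\otimes H^{0,1}(S)\to H^{1,1}(S)$ is isomorphic to $\chi_6$.
\end{enumerate}
\end{theorem}

\begin{proposition}\label{prop.holonomy}
There is an isomorphism of graded Lie algebras $\h(S)\cong\fq$ under which the $X_v$ span $H^{1,0}(S)^\vee$ and the $Y_v$ span $H^{0,1}(S)^\vee$.
\end{proposition}

\begin{proof}
The group $U_3(3)$ embeds in $G_2$ as a subgroup acting irreducibly on $V$, see \cite{CW}. Since $V$ is self-dual, its restriction is $\chi_3$. Comparing \eqref{eq.decomp} with \eqref{eq.finite}, we see that the summands $V_1,V_7,V_{14},V_{27}$ of $V\otimes V$ restrict to $\chi_1,\chi_3,\chi_6,\chi_{10}$. Thus every $U_3(3)$-submodule of $V\otimes V$ is a $G_2$-submodule, and is determined by its isomorphism class.

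Choose $U_3(3)$-equivariant isomorphisms $v\mapsto X_v$ and $v\mapsto Y_v$ from $V$ to $H^{1,0}(S)^\vee$ and $H^{0,1}(S)^\vee$. The kernel $K$ of the cup product is the direct sum of its components of types $(2,0)$, $(1,1)$ and $(0,2)$, and the last one is conjugate to the first. By Theorem~\ref{thm.DR}(2), the annihilator of each of the outer components is $V_{14}\subset\bigwedge^2V$. These are the relations \eqref{eq.R1}. By Theorem~\ref{thm.DR}(3), the annihilator of the middle component is $V_1\oplus V_7\oplus V_{27}\subset V\otimes V$. These are the relations \eqref{eq.R2}.
\end{proof}

\noindent\textbf{Proof of Theorems~\ref{thm.main1} and~\ref{thm.main2}.}
Proposition~\ref{prop.holonomy} and Theorem~\ref{thm.presentation} give $\h(S)\cong\ft$. By Theorem~\ref{thm.formality}, the Malcev Lie algebra of $\Gamma$ is the degree completion $\widehat\ft$ of $\ft$.

Each of the $n+1$ monomials $w$ of degree $n$ contributes $7$ to $\phi_n(\Gamma)$ if $|w|\ne0$, and $14+\dim Z_w$ if $|w|=0$. For $k\geq 1$ and $n=3k$, $3k+1$, $3k+2$, the number of monomials with $|w|=0$ is respectively $k+1$, $k$, $k+1$. The number of those with $Z_w\ne0$ is respectively $k-1$, $k$, $k+1$. The formulas in (1) follow. Since $S$ is not fibred, this also proves Theorem~\ref{thm.main1}.

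The subalgebra $\ft\subset\widehat\ft$ maps onto $\g$, so $\widehat\ft$ is not solvable. As $\dim\g=28$, the multilinear identity
\[ \sum_{\tau\in S_{29}}\operatorname{sgn}(\tau)\,\ad(a_{\tau(1)})\cdots\ad(a_{\tau(29)})(b)=0\]
holds in $\g$, hence in $\g\otimes\C[[x,y]]$. The algebra $\widehat\ft$ is a central extension of a subalgebra of the latter. So it satisfies the non-trivial identity obtained by bracketing the left hand side with one more variable. A non-abelian free Lie algebra contains free Lie algebras of every finite rank, and therefore satisfies no non-trivial identity. This proves (2). \qed

\medskip

\noindent\textbf{Proof of Theorem~\ref{thm.main3}.}
We identify $\h(S)$ with $\ft$. By Proposition~\ref{prop.irreps}, condition (3) holds if and only if $\ft$ has an irreducible representation of dimension $n$. The equivalence of (2) and (3) is then Proposition~\ref{prop.betti}.

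Slope stability implies Gieseker stability. So by Proposition~\ref{prop.stable} both versions of (1) are equivalent to the existence of an irreducible representation of $\ft$ of dimension $n$ that vanishes on $\ft_x$. This implies (3). Conversely, let $n=\prod_{i=1}^r\dim W_i$, with the $W_i$ irreducible representations of $\g$. The points $P_i=(0,i)$ lie in distinct $\mu_3$-orbits. Hence $\bigotimes_i\ev_{P_i}^*W_i$ is irreducible, and it vanishes on $\ft_x$.

Finally, the non-trivial irreducible representations of $\so_8(\C)$ of dimension at most $160$ have dimensions $8,28,35,56,112,160$. The only product of two or more of these numbers in the same range is $64$. \qed

\begin{remark}
The deformations of rank $8$ are explicit. Let $\omega_k$ and $\eta_k$ be the bases of $H^{1,0}(S)$ and $H^{0,1}(S)$ dual to $X_{e_k}$ and $Y_{e_k}$. The operators $d+s\sum_k\omega_k\,e_k^+$, for $s\in\C$, are flat holomorphic connections on $\Oh_S^{\oplus8}$. For small $s>0$, the operators $\debar+s\sum_k\eta_k\,e_k^-$ define stable bundles of rank $8$.

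By \cite{BC}, the sums of $n$ line bundles form an irreducible component of the moduli space of semistable sheaves near $[\Oh_S^{\oplus n}]$. For the integers $n$ of Theorem~\ref{thm.main3}, at least one further component passes through this point.
\end{remark}

\end{document}
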